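\documentclass[11pt]{article}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cS}{\mathcal S}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\Rc}{\check R}
\newcommand{\tQ}{\widetilde Q}
\newcommand{\tH}{\widetilde H}
\newcommand{\ot}{\otimes}

\title{Asymptotic Completeness for Integrable Spin Chains\\ without a Gap Assumption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove asymptotic completeness, for any number of magnons, for infinite spin chains built from rational or trigonometric solutions of the Yang--Baxter equation that satisfy a one-site nondegeneracy condition. The result covers the gapless isotropic chains of arbitrary spin and rank, and the one-loop dilatation operator of $\mathcal N=4$ Yang--Mills theory. It follows from a general criterion: completeness holds if there are no flat bands and the total conserved charges of two distant groups of particles determine their momenta up to finitely many possibilities. The proof uses no Bethe vectors, no spectral gap and no positivity of the energy.
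\end{abstract}

\tableofcontents

\section{Introduction}

A many-body system is asymptotically complete if every state breaks up, at large times, into freely moving bound clusters. For Schr\"odinger operators with short-range forces this was proved by Sigal and Soffer \cite{SS} and by Graf \cite{G}. Both proofs depend on the quadratic dispersion law. For particles on a lattice, such as the magnons of a spin chain, much less is known; see \cite[\S7.2]{BDN} for the problem and \cite{So} for recent work on three quasi-particles. For the Heisenberg ferromagnet, scattering states were constructed by Hepp \cite{He}, and Graf and Schenker \cite{GS} proved completeness for two magnons.

For integrable chains one has expected since Bethe \cite{Be} that completeness holds for every number of magnons, the bound clusters being ``strings''. Babbitt and Thomas \cite{BT} proved this for the isotropic chain of spin $1/2$ by means of an explicit Plancherel formula. Plancherel formulas for the anisotropic chain of spin $1/2$ were studied in \cite{BG,BCPS}, and contour integral inversion formulas for coloured stochastic vertex models were obtained in \cite{BW}. All these works start from explicit Bethe wave functions. For a general Lie algebra and a general representation such formulas are either unavailable or very complicated.

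Here we prove completeness directly from the conservation laws. The first result, Theorem \ref{th:crit}, is a criterion which applies to any chain with commuting local charges. Its main hypothesis is algebraic. It forces the wave functions to satisfy a linear recurrence in each gap between neighbouring particles. The roots of the recurrence on the unit circle then give an exact intertwiner between the chain and two decoupled copies of it, and completeness follows by induction on the number of particles. The idea of extracting such an intertwiner from the unitary exponents comes from harmonic analysis on $p$-adic spaces, where it is due to Harish-Chandra and Bernstein; see \cite[Ch.~11]{SV}.

The second result, Theorem \ref{th:main}, is that the criterion holds for Yang--Baxter chains. We show that the transfer operator of the infinite chain inherits polynomial identities from finite inhomogeneous chains, where it is triangular. As by-products, the bound states of each degree form finitely many rigid patterns labelled by a real rapidity, and the scattering is elastic. We do not treat trigonometric chains at roots of unity, and we do not compute the list of patterns for particular models.

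\section{Spin chains with a vacuum}

\subsection{Local charges}

Let $V=\bigoplus_{n\ge0}V_n$ be an orthogonal sum of finite-dimensional Hilbert spaces, with $V_0=\C e$ and $\|e\|=1$. The space $V$ may be infinite-dimensional. Fix a homogeneous orthonormal basis containing $e$. A \emph{configuration} assigns a basis vector to each site of $\Z$, and assigns $e$ to all but finitely many sites. The remaining sites are \emph{occupied}. The distances between consecutive occupied sites are the \emph{gaps}.

Let $\cH_N$, $N\ge1$, be the $\ell^2$-space of configurations of total degree $N$, and let $U$ be the shift to the right. A \emph{local charge} of range $\rho$ is the sum $Q=\sum_x q_x$ of the translates of a self-adjoint operator on $V^{\ot\rho}$ which preserves the degree and kills $e^{\ot\rho}$. It is bounded on $\cH_N$. Its matrix has finite rows and columns, so it also acts on arbitrary functions of configurations.

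We consider a commuting sequence of local charges $Q_1=H,Q_2,\dots$, and put $Q_0=U$. On a product $\cH_{N_1}\ot\dots\ot\cH_{N_s}$ we write $\tQ_0=U\ot\dots\ot U$. For $j\geq 1$ we write $\tQ_j$ for the sum of the operators $Q_j$ acting in the factors, and $\tH=\tQ_1$. Define
\[
J:\cH_{N_1}\ot\dots\ot\cH_{N_s}\longrightarrow\cH_{N_1+\dots+N_s}
\]
by sending $c_1\ot\dots\ot c_s$ to the union of these configurations if each $c_i$ lies strictly to the left of $c_{i+1}$, and to zero otherwise. These maps are partial isometries and are associative. They commute with translations, and
\begin{equation}\label{local}
Q_jJ(c_1\ot\dots\ot c_s)=J\tQ_j(c_1\ot\dots\ot c_s)
\end{equation}
if the $c_i$ are in this order and their mutual distances are at least the range of $Q_j$.

\subsection{Bound states and completeness}

The Fourier transform in the position $X$ of the leftmost occupied site gives $\cH_N=\int^\oplus\cH_N(k)\,dk$, where $k\in\R/2\pi\Z$, $U=e^{-ik}$ and $X=i\partial_k$. Each fibre is the $\ell^2$-space of configurations with $X=0$. A \emph{bound state} is a joint eigenvector of all the $Q_j(k)$ in the fibre.

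A \emph{band} consists of an open interval of momenta, a real-analytic function $E(k)$, and a finite orthonormal family of eigenvectors of $H(k)$ with eigenvalue $E(k)$. We require these vectors to be smooth in $k$ and to decay, with each of their $k$-derivatives, exponentially in the diameter of the configuration, locally uniformly in $k$. The \emph{velocity} of the band is $v=E'(k)$.

We shall see that, outside finitely many momenta, the span of the bound states is the orthogonal sum of finitely many bands. Let $\cB_N\subset\cH_N$ be its direct integral, and put
\[
\cS_N=\bigoplus_{s\ge1}\ \bigoplus_{N_1+\dots+N_s=N}\cB_{N_1}\ot\dots\ot\cB_{N_s}.
\]
Let $\cS_N^+$ be the subspace where $v_1<\dots<v_s$, and $\cS_N^-$ the subspace where $v_1>\dots>v_s$. The chain is \emph{asymptotically complete} if for every $N$ the strong limits
\begin{equation}\label{wave}
\Omega^\pm=\lim_{t\to\pm\infty}e^{itH}Je^{-it\tH}:\ \cS_N\longrightarrow\cH_N
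\end{equation}
exist and map $\cS_N^\pm$ unitarily onto $\cH_N$.

\subsection{Yang--Baxter chains}

Let $\Rc(u)$ be a degree preserving operator on $V\ot V$ whose entries are rational functions of $w$. Here $w=u$ in the \emph{rational} case, and $w=e^{\kappa u}$ with $\kappa\ne0$ in the \emph{trigonometric} case. Write $\Rc_x$ for its action on the sites $x,x+1$. We assume that $\Rc(u)$ is unitary for real $u$ near $0$, and that
\begin{equation}\label{YB}
\Rc_1(v)\Rc_2(u+v)\Rc_1(u)=\Rc_2(u)\Rc_1(u+v)\Rc_2(v),
\end{equation}
\[
\Rc(u)=1+iuh+O(u^2),\qquad \Rc(u)\,e\ot e=e\ot e .
\]
The Hamiltonian is $H=\sum_xh_x$.

Put $R=\sigma\Rc$, where $\sigma$ is the flip, and let $A(u)=\langle e|R(u)|e\rangle\in{\rm End}\,V$ be its matrix element in the first factor. By \eqref{YB} the operators $A(u)$ commute. Hence they are simultaneously triangular on each $V_n$. Denote by $\lambda_a(u)$ the diagonal entries on the spaces $V_n$ with $n\ge1$, and put $\deg a=n$. These functions are rational in $w$. We call $\Rc$ \emph{nondegenerate} if
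\begin{itemize}
\item[(N1)] each $\lambda_a$ has a finite nonzero limit at $w=\infty$, and in the trigonometric case also at $w=0$;
\item[(N2)] no product $\lambda_{a_1}(u-\xi_1)\cdots\lambda_{a_s}(u-\xi_s)$ with $s\ge1$ and $\xi_r\in\C$ is constant.
\end{itemize}
In the examples of Section \ref{appl} these conditions are read off from the behaviour of $R$ at infinity.

\begin{theorem}\label{th:main}
Let $\Rc$ be nondegenerate. Then the chain with Hamiltonian $H$, equipped with the charges \eqref{charges}, is asymptotically complete. The spectrum of $H$ on $\cH_N$ is purely absolutely continuous. For almost every $k$, the operator $H(k)$ has no singular continuous spectrum and the bound states span its pure point subspace.
\end{theorem}

The proof occupies the next two sections.

\section{A criterion for asymptotic completeness}

In this section $Q_1=H,Q_2,\dots$ are arbitrary commuting local charges.

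\subsection{The finiteness condition}

A \emph{cut} of $N$ is a decomposition $N=N_1+N_2$ with $N_1,N_2\ge1$. Put $\cK=\cH_{N_1}\ot\cH_{N_2}$ and $W=1\ot U^{-1}$. Let $\cC$ be the commutative algebra of operators on $\cK$ generated by $U^{\pm1},Q_1,\dots,Q_m$ acting in either factor. No completion is taken, and its characters need not respect adjoints. Our main hypothesis is the following.

\begin{itemize}
\item[(F)] For every $N$ there is $m\geq 1$ such that, for each cut and each $p=(p_0,\dots,p_m)\in\C^{m+1}$, the element $W$ takes only finitely many values on the characters $\chi:\cC\to\C$ with $\chi(\tQ_j)=p_j$ for $0\le j\le m$.
\end{itemize}

We fix $N$ and such an $m$. We use the following standard facts on semialgebraic sets \cite{BCR}. They are stable under projections and admit semialgebraic selections. Countable semialgebraic sets are finite. A semialgebraic function of one variable is analytic outside finitely many points.

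\begin{lem}\label{rel}
Assume {\rm(F)}. There is a monic polynomial $P(p;z)$ in $z$, of degree $D$ independent of $p$, such that for each cut
\begin{equation}\label{PW}
P(p;W)=\sum_{j=0}^mG_j(p)\,(\tQ_j-p_j).
\end{equation}
Here the $G_j(p)$ lie in a fixed finite-dimensional subspace of $\cC$. The $G_j$ and the coefficients of $P$ are semialgebraic functions of $p$.
\end{lem}

\begin{proof}
Fix a cut. By (F) and the Nullstellensatz, a relation \eqref{PW} with some monic $P$ exists for each $p$. Let $S_l$ be the set of those $p$ for which $P$, and the $G_j$ as polynomials in the generators, can be taken of degree at most $l$. It is defined by the solvability of linear systems depending polynomially on $p$, so it is constructible.

The sets $S_l$ increase and cover $\C^{m+1}$. An irreducible complex variety is not a countable union of proper closed subvarieties. By Noetherian induction, some $S_l$ is therefore all of $\C^{m+1}$. Multiplying by powers of $W$ we make the degree of $P$ constant, and we then choose a solution semialgebraically. Finally we multiply the polynomials of the different cuts.
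\end{proof}

Write $\cK=\bigoplus_{n\in\Z}\cK_n$, where $n$ is the position of the leftmost occupied site of the second configuration minus that of the rightmost occupied site of the first. Let $\pi_n$ and $\pi_{\ge n}$ be the corresponding projections. The maps $\Gamma_n=\pi_0W^n$ identify $\cK$ with $\ell^2(\Z,\cK_0)$. Each element of $\cC$ commutes with $W$ and changes $n$ by a bounded amount. By \eqref{local} there is $n_0\geq 1$ such that
\begin{equation}\label{far}
\Gamma_n\,G\,(\tQ_jJ^*-J^*Q_j)=0\qquad(n\ge n_0,\ 0\le j\le m)
\end{equation}
for all cuts, for $G=1$ and for all $G$ in the subspace of Lemma \ref{rel}.

\subsection{Analyticity of bound states}

\begin{lem}\label{bands}
Assume {\rm(F)}. Outside finitely many momenta, the joint eigenspaces of $Q_1(k),\dots,Q_m(k)$ form finitely many bands, and their sum is the span of the bound states. On each band $E$ is a semialgebraic function of $e^{ik}$.
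\end{lem}

\begin{proof}
Let $\psi\in\cH_N(k)$ be a joint eigenvector with eigenvalues $p_j$, and put $p_0=e^{-ik}$. Extend $\psi$ to a function on all configurations with $U\psi=p_0\psi$. By \eqref{PW} and \eqref{far}, we have $\Gamma_nP(p;W)J^*\psi=0$ for $n\ge n_0$.

Fix the sequence of basis vectors at the occupied sites, and regard $\psi$ as a function of the gaps. We have shown that in each gap variable it satisfies the recurrence with characteristic polynomial $z^{n_0}P(p;z)$. Since $\psi$ tends to zero, only roots in the open unit disc contribute. Replace all other roots by $0$, and call the resulting polynomial $b_p$. It has degree $D+n_0$ and depends semialgebraically on $p$.

A function which satisfies the recurrence $b_p$ in every gap is determined by its values on the finitely many configurations with all gaps at most $D+n_0$. The vector $y$ of these values is arbitrary. Every other value is linear in $y$ and polynomial in the coefficients of $b_p$, and the function decays exponentially.

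The eigenvalue equations thus become countably many polynomial equations in $p_0^{\pm1},p_1,\dots,p_m$, the coefficients of $b_p$, and $y$. By Hilbert's basis theorem finitely many of them suffice. Hence the pairs $(p,y)$ which give eigenvectors form a semialgebraic set.

For each $k$ there are at most countably many joint eigenvalues, hence finitely many. Outside finitely many momenta, they form finitely many analytic semialgebraic branches $p(k)$. After removing finitely many further momenta, $b_{p(k)}$ and a basis of initial vectors $y(k)$ are analytic along each branch. The roots of $b_{p(k)}$ stay inside the unit disc for nearby complex $k$. Cauchy's estimates then give the decay of the derivatives, and Gram--Schmidt orthogonalization preserves it.

Finally, these eigenspaces are finite-dimensional and invariant under all the $Q_j(k)$, so they are spanned by bound states.
\end{proof}

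Our second hypothesis excludes flat bands.
\begin{itemize}
\item[(B)] The function $E$ is nonconstant on each band of Lemma \ref{bands}, for every $N$.
\end{itemize}
Since $k$ is not a semialgebraic function of $e^{ik}$ on any interval, (B) implies that the velocity $E'$ is also nonconstant.

\begin{prop}\label{cook}
Assume {\rm(F)} and {\rm(B)}. The limits \eqref{wave} exist and are partial isometries with initial spaces $\cS_N^\pm$. Their ranges contain $\cB_N$ and are invariant under $U^{\pm1}$ and all $Q_j$.
\end{prop}

\begin{proof}
This is Cook's argument; compare \cite{He}. The velocities are analytic and nonconstant, so they are pairwise distinct for almost all momenta. It is therefore enough to consider products $\varphi=\varphi_1\ot\dots\ot\varphi_s$ of smooth compactly supported sections of bands, whose velocities lie in the interiors of pairwise disjoint compact intervals $I_1,\dots,I_s$.

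Integration by parts in $k$ and the exponential decay show that $e^{-itH}\varphi_r$ is supported on configurations contained in $tI_r$, up to an error of norm $O(|t|^{-2})$. If the intervals $tI_r$ are not in increasing order, then $Je^{-it\tH}\varphi\to0$. If they are, then \eqref{local} gives
\[
\|(Q_jJ-J\tQ_j)e^{-it\tH}\varphi\|=O(|t|^{-2}).
\]
For $j=1$ this proves that the limit exists. For general $j$ it proves $Q_j\Omega^\pm\varphi=\Omega^\pm\tQ_j\varphi$. Moreover $J$ asymptotically preserves scalar products of such vectors within one summand of $\cS_N$.

The diameter of each cluster stays bounded in probability, while the distances between clusters tend to infinity. Hence different summands have orthogonal images. On the summand $\cB_N$ the limit is the identity.
\end{proof}

\subsection{Factorization at a large gap}

For a Borel set $\Delta\subset S^1\times\R^m$ let $\cH_\Delta\subset\cH_N$ be the corresponding spectral subspace of $\mathbf Q=(Q_0,\dots,Q_m)$. The next statement is the main step. Note that the estimate is in operator norm.

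\begin{prop}\label{key}
Assume {\rm(F)}. The set $S^1\times\R^m$ has a countable Borel partition such that for each piece $\Delta$ and each cut there is a bounded operator $I:\cH_\Delta\to\cK$ with
\begin{equation}\label{inter}
\tQ_jI=IQ_j\quad(0\le j\le m),\qquad
\lim_{n\to\infty}\bigl\|\pi_{\ge n}(J^*-I)|_{\cH_\Delta}\bigr\|=0 .
\end{equation}
\end{prop}

\begin{proof}
Choose the partition so that on each piece the $G_j$ and the coefficients of $P$ are bounded, and
\[
P(p;z)=P_-(p;z)\prod_r(z-z_r(p))^{m_r}
\]
with Borel functions $z_r$ and constant $m_r$. We may also require the following, for some $\varepsilon>0$ depending on the piece. The roots of $P_-$ have modulus at most $1-\varepsilon$. The $z_r$ are at mutual distances at least $\varepsilon$. For each $r$, either $|z_r|=1$ on $\Delta$ or $|z_r|\ge1+\varepsilon$ on $\Delta$.

Consider sequences $(Y_n)_{n\ge n_0}$ of operators $\cH_\Delta\to\cK_0$ which satisfy
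\begin{equation}\label{sq}
\sum_n\|Y_n\psi\|^2\le C\|\psi\|^2
\end{equation}
for some $C$. They form a module over the ring of polynomials in $z$ with bounded Borel coefficients on $\Delta$. Here $z$ acts by $Y_n\mapsto Y_{n+1}$, and a function $g$ acts by $Y_n\mapsto Y_ng(\mathbf Q)$.

The sequence $Y_n=\Gamma_nJ^*|_{\cH_\Delta}$ belongs to this module. Regard \eqref{PW} as an identity in the algebraic tensor product of $\cC$ with the bounded Borel functions on $\Delta$, and apply to it the linear map $G\ot g\mapsto\Gamma_nGJ^*g(\mathbf Q)$. By \eqref{far} the right side goes to zero. Hence $P$ annihilates $Y$.

The resultants of the factors of $P$ are bounded away from zero, so these factors are pairwise comaximal in our ring. Therefore
\[
Y=Y^-+\sum_rY^{(r)},
\]
where each summand satisfies \eqref{sq} and is annihilated by its own factor. The norm of $Y_n^-$ decreases exponentially, by the corresponding uniform bound for the powers of the companion matrix of $P_-$.

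The sequence $Y^{(r)}_nz_r(\mathbf Q)^{-n}$ is a polynomial in $n$. It is bounded in norm, so it is a constant $C_r$. If $|z_r|\ge1+\varepsilon$ it tends to zero, and $C_r=0$. We keep only the indices with $|z_r|=1$, and define $I$ by
\[
\Gamma_nI=\sum_rC_r\,z_r(\mathbf Q)^n\qquad\text{for all }n\in\Z .
\]
Since $z_r(\mathbf Q)$ is unitary, for every $l\ge0$ we have
\[
\sum_{n\ge n_0-l}\|C_rz_r(\mathbf Q)^n\psi\|^2
=\sum_{n\ge n_0}\|Y_n^{(r)}z_r(\mathbf Q)^{-l}\psi\|^2\le C\|\psi\|^2 .
\]
So $I$ is bounded. The limit in \eqref{inter} holds because $\Gamma_n(J^*-I)=Y_n^-$ for $n\ge n_0$.

It remains to show that $L=\tQ_jI-IQ_j$ vanishes. On $\ell^2(\Z,\cK_0)$ the operator $\tQ_j$ is a finite convolution with operator coefficients. Hence $\Gamma_nL=\sum_rL_rz_r(\mathbf Q)^n$ for all $n$, with bounded operators $L_r$. By \eqref{far} and the limit just proved, $\|\Gamma_nL\|\to0$ as $n\to+\infty$. The Vandermonde matrix of the $z_r$ has a bounded inverse on $\Delta$, so $\|L_rz_r(\mathbf Q)^n\|\to0$ for each $r$. This norm equals $\|L_r\|$, and therefore $L=0$.
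\end{proof}

\subsection{Completeness of the wave operators}

\begin{theorem}\label{th:crit}
A chain with commuting local charges satisfying {\rm(F)} and {\rm(B)} is asymptotically complete, and the spectral assertions of Theorem \ref{th:main} hold for it.
\end{theorem}

\begin{proof}
We begin with a remark. On a product of $s\ge2$ bands the map
\[
(k_1,\dots,k_s)\mapsto\Bigl(\sum k_r,\ \sum E_r(k_r)\Bigr)
\]
is a submersion almost everywhere. So on such a product the joint spectral measure of $(\tQ_0,\tH)$ is absolutely continuous on $S^1\times\R$.

We prove by induction on $N$ that $\Omega^+$ is onto; the case of $\Omega^-$ is the same. For $N=1$ the fibres are finite-dimensional and $\cB_1=\cH_1$. Let $N>1$, fix a piece $\Delta$ of Proposition \ref{key}, and let $\Pi$ be the projection onto $\cH_\Delta\cap({\rm Ran}\,\Omega^+)^\perp$. By Proposition \ref{cook}, $\Pi$ commutes with all $Q_j$, and it is enough to prove that $\Pi=0$. Take $\psi=\Pi\psi$ and put $\psi_t=e^{-itH}\psi$.

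\emph{Step 1: the gaps of $\psi_t$ stay bounded.} Fix a cut. By the induction hypothesis, $I\psi=(\Omega^+\ot\Omega^+)\varphi$ for some $\varphi\in\cS_{N_1}\ot\cS_{N_2}$. Thus, as $t\to+\infty$,
\[
I\psi_t=e^{-it\tH}I\psi=(J\ot J)e^{-it\tH}\varphi+o(1).
\]
As in the proof of Proposition \ref{cook}, any two of the freely moving clusters separate. Hence $\pi_lI\psi_t\to0$ for each fixed $l$. Now use the associativity of $J$, and Proposition \ref{cook} in degree $N$. We obtain a vector $\eta\in{\rm Ran}\,\Omega^+$ such that, for each fixed $n\ge1$,
\[
J\pi_{\ge n}I\psi_t=JI\psi_t+o(1)=e^{-itH}\eta+o(1).
\]
Denote the norm in \eqref{inter} by $\delta_n$. Then
\[
\|\pi_{\ge n}J^*\psi_t\|^2\le|\langle\psi_t,J\pi_{\ge n}I\psi_t\rangle|+\delta_n\|\psi\|^2
=|\langle\psi,\eta\rangle|+o(1)+\delta_n\|\psi\|^2 ,
\]
and $\langle\psi,\eta\rangle=0$. Let $F_n$ be the projection onto the configurations with all gaps less than $n$. For every $\phi\in\cH_N$,
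\begin{equation}\label{cuts}
\|(1-F_n)\phi\|^2\le\sum_{\rm cuts}\|\pi_{\ge n}J^*\phi\|^2 .
\end{equation}
We conclude that $\lim_{n\to\infty}\limsup_{t\to+\infty}\|(1-F_n)\psi_t\|=0$.

\emph{Step 2: $I\psi=0$.} The projection $F_n$ has finite rank in each fibre. By Wiener's theorem, if $\phi$ lies in the continuous subspace of $H(k)$, the time average of $\|F_ne^{-itH(k)}\phi\|^2$ is zero. Integrating over $k$ and using Step 1, we see that $\psi(k)$ lies in the pure point subspace of $H(k)$ for almost all $k$.

The $(U,H)$-spectral measure of $\psi$ is therefore carried by
\[
Z=\{(e^{-ik},E):E\text{ is an eigenvalue of }H(k)\}.
\]
By weak compactness of the unit ball, $Z$ is a countable union of closed sets. Its sections are countable, so it has planar measure zero. By \eqref{inter}, the spectral measure of $I\psi$ is also carried by $Z$. But it is absolutely continuous, by the induction hypothesis and the initial remark. Hence $I\psi=0$.

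\emph{Step 3: $\Pi=0$.} We now have $I\Pi=0$ for every cut. By \eqref{inter} and \eqref{cuts}, $\|(1-F_n)\Pi\|\to0$. So for almost all $k$ the projection $\Pi(k)$ is compact, and hence of finite rank. It commutes with all $Q_j(k)$, so its range is spanned by bound states. Thus ${\rm Ran}\,\Pi\subset\cB_N\subset{\rm Ran}\,\Omega^+$, and $\Pi=0$.

This proves completeness. By the initial remark, the joint spectral measure of $(U,H)$ on $\cB_N^\perp$ is absolutely continuous. On $\cB_N$ the operator $H$ is multiplication by nonconstant analytic functions. These two facts give the spectral assertions.
\end{proof}

\section{Calculations for Yang--Baxter chains}

We now verify (F) and (B) for a nondegenerate $\Rc$.

\subsection{The transfer operator}

The product
\[
T(u)=\cdots\Rc_{1}(u)\Rc_0(u)\Rc_{-1}(u)\cdots
\]
is well defined on finitely supported vectors as a power series in $u$. Indeed, the factors far to the left of the support act trivially, and each step beyond its right end costs a factor $u$. Put
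\begin{equation}\label{charges}
\tau(u)=UT(u)=\sum_{j\ge0}\tau_ju^j=U\exp\Bigl(i\sum_{j\ge1}Q_ju^j\Bigr).
\end{equation}
By the Campbell--Hausdorff formula, $iQ_j$ is a translation invariant sum of iterated commutators of at most $j$ Taylor coefficients of the operators $\log\Rc_x(u)$. These coefficients are skew-adjoint and kill $e\ot e$. So $Q_j$ is a local charge of range $j+1$, as in \cite{Lu}, and $Q_1=H$.

On $V^{\ot L}$ consider also
\[
\tau_L(u;\xi)=\langle e|\,R_{0L}(u-\xi_L)\cdots R_{01}(u-\xi_1)\,|e\rangle,
\]
where the matrix element is taken in the auxiliary factor $0$. The vector $e\ot e$ and its dual covector are fixed by $R$. Hence \eqref{YB} implies that these operators commute for different $u$.

The product $R_{0L}(u)\cdots R_{01}(u)$ equals $\Rc_{L-1}(u)\cdots\Rc_0(u)$ followed by the cyclic shift. So any given polynomial in the Taylor coefficients of $\tau_L(u;0)$ acts on a given configuration on the positive sites as the same polynomial in the $\tau_j$, once $L$ is large. In particular the $Q_j$ commute, and every polynomial in the $\tau_j$ is a bounded normal operator on $\cH_N$.

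\subsection{Eigenvalues of the transfer operator}

By (N1) we can write $\lambda_a=c_a\prod_l(w-\alpha_l)/(w-\beta_l)$, with $c_a\neq 0$, and with $\alpha_l,\beta_l\ne0$ in the trigonometric case. We compactify the family of its translates. For $x=[x_0:x_1]\in\PP^1$ replace each factor $w-\alpha$, in the numerator and in the denominator, by
\[
x_0(w-\alpha)-x_1\quad\text{(rational case)},\qquad x_0w-x_1\alpha\quad\text{(trigonometric case)}.
\]
These polynomials are never identically zero. We obtain all translates of $\lambda_a$, and at one or two boundary points of $\PP^1$ we obtain the nonzero constants of (N1).

For a word $\mathbf a=(a_1,\dots,a_s)$ and $\mathbf x\in(\PP^1)^s$, let $\Lambda_{\mathbf a,\mathbf x}=f_{\mathbf a,\mathbf x}/g_{\mathbf a,\mathbf x}$ be the product of these functions, written without cancellation. Fix $N$, and let $d$ bound the degrees in $w$ of $f_{\mathbf a,\mathbf x}$ and $g_{\mathbf a,\mathbf x}$ for the finitely many words of total degree at most $N$.

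\begin{lem}\label{fin}
For a given word $\mathbf a$ and a given function $\Lambda$, there are only finitely many $\mathbf x$ with $\Lambda_{\mathbf a,\mathbf x}=\Lambda$.
\end{lem}

\begin{proof}
Let $\Theta\subset\C$ be the countable group generated by the zeros and poles, in the $u$-plane, of $\Lambda$ and of all the $\lambda_a$. Consider the factors $\lambda_{a_r}(u-\xi_r)$ with $\xi_r\in\C\setminus\Theta$. Their zeros and poles lie outside $\Theta$, while those of $\Lambda$ and of the other factors lie in $\Theta$. So their product has no zeros or poles, and by (N1) it is constant. By (N2) there are no such factors. The solutions $\mathbf x$ thus form a countable algebraic set, which is finite.
\end{proof}

Let $X_N^m\subset\C[u]/(u^{m+1})$ be the set of jets $\Lambda$ such that
\begin{equation}\label{jet}
\Lambda\,g_{\mathbf a,\mathbf x}\equiv f_{\mathbf a,\mathbf x}\pmod{u^{m+1}}
\end{equation}
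for some word $\mathbf a$ of total degree $N$ and some $\mathbf x$. It is Zariski closed, because $(\PP^1)^s$ is projective.

\begin{prop}\label{ident}
If a polynomial $\Phi$ vanishes on $X_N^m$, then $\Phi(\tau_0,\dots,\tau_m)=0$ on $\cH_N$.
\end{prop}

\begin{proof}
We use the triangularity familiar from the theory of $q$-characters \cite{FR}. Consider $\tau_L(u;\xi)$ in total degree $N$. The auxiliary space can only carry degree to the right. So $\tau_L$ does not decrease $\sum_xx\deg_x$, where $\deg_x$ is the degree at the site $x$. The terms which preserve this sum are those in which the auxiliary space stays in the state $e$, and they add up to $\bigotimes_xA(u-\xi_x)$. Hence the operators $\tau_L(u;\xi)$ are simultaneously triangular, with diagonal entries
\[
\prod_{x\ {\rm occupied}}\lambda_{a_x}(u-\xi_x).
\]

Choose the $\xi_x$ small, and pairwise incongruent modulo the group generated by the zeros and poles of the $\lambda_a$. Each $\lambda_a$ has a zero, by (N1) and (N2). So a diagonal entry determines the set of occupied sites. Every joint generalized eigenspace therefore has dimension at most $\nu=\dim(V^{\ot N})_N$, which does not depend on $L$.

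The jets of the diagonal entries lie in $X_N^m$. Hence $\Phi^\nu$ vanishes on the Taylor coefficients of $\tau_L(u;\xi)$. By continuity this remains true for $\xi=0$. Taking $L$ large, we get $\Phi(\tau_0,\dots,\tau_m)^\nu=0$ on every configuration. A nilpotent normal operator is zero.
\end{proof}

Let us deduce (F), with $m=5d$. A character $\chi$ of $\cC$ sends $\tau(u)\ot1$ and $1\ot\tau(u)$ to $m$-jets $\Lambda_1$ and $\Lambda_2$. By Proposition \ref{ident}, $\Lambda_i\in X_{N_i}^m$. The order of $g_{\mathbf a,\mathbf x}$ at $u=0$ is at most $d$. So \eqref{jet} shows that $\Lambda_i$ agrees modulo $u^{4d+1}$ with a function $\Lambda_{\mathbf a_i,\mathbf x_i}$ which is regular at $u=0$.

By \eqref{charges}, the numbers $\chi(\tQ_j)$ determine the $m$-jet of $\Lambda_1\Lambda_2$. A rational function of degree at most $2d$ is determined by its jet modulo $u^{4d+1}$. Hence these numbers determine the function $\Lambda_{\mathbf a_1,\mathbf x_1}\Lambda_{\mathbf a_2,\mathbf x_2}$. By Lemma \ref{fin}, applied to the concatenated words, there are finitely many possibilities for $(\mathbf a_2,\mathbf x_2)$. So there are finitely many for $\chi(W)=\Lambda_2(0)^{-1}$, and (F) holds.

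We record one more consequence. Let $\Lambda(u)$ be a point of the joint spectrum of all the $\tau_j$ on $\cH_N$. For each $m$, the pairs $(\mathbf a,\mathbf x)$ satisfying \eqref{jet} form a nonempty compact set, and these sets decrease with $m$. Therefore
\begin{equation}\label{spec}
\Lambda=\Lambda_{\mathbf a,\mathbf x}\quad\text{for some $\mathbf a$ of total degree $N$ and some $\mathbf x$.}
\end{equation}
In particular $\Lambda$ is determined by its $5d$-jet. Thus $\tau(u)$ acts on each band of Lemma \ref{bands} by a scalar $\Lambda_k(u)$ of the form \eqref{spec}.

\subsection{The boost and the absence of flat bands}

Let $B=\sum_xx\,h_x$ be the boost operator of \cite{Te}. Differentiating \eqref{YB} at $v=0$ gives
\[
i\bigl(h_xT-Th_{x+1}\bigr)=T^{[x]}-T^{[x+1]},
\]
where $T^{[x]}$ is the product $T(u)$ with the factor $\Rc_x$ differentiated. Multiply by $x$ and sum. On finitely supported vectors the sums are finite in each order in $u$, and we obtain $T'=i[B,T]+iTH$. Since $UBU^{-1}=B-H$, this means
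\begin{equation}\label{boost}
\tau'(u)=i[B,\tau(u)].
\end{equation}
The identity extends to rapidly decreasing vectors, and so to smooth compactly supported sections of a band.

The operator $B-XH$ commutes with $U$, and its matrix elements grow at most linearly with the diameter. So the compression of $B$ to a band is $iE(k)\partial_k$ plus multiplication by a matrix function of $k$. The band is invariant under the $\tau_j$ and their adjoints. Compressing \eqref{boost} we get
\begin{equation}\label{transport}
\partial_u\Lambda_k(u)=-E(k)\,\partial_k\Lambda_k(u).
\end{equation}
For the eigenvalues $q_j(k)$ of the charges this reads $(j+1)q_{j+1}=-Eq_j'$ for $j\ge1$, where $q_1=E$.

Suppose that $E$ is constant on the band. Then $q_j=0$ for $j\ge2$, and $\Lambda_k(u)=e^{-ik+iEu}$. By \eqref{spec} and (N1), this function is rational in $w$, and its limit at $w=\infty$ belongs to a finite subset of $\C^*$ which does not depend on $k$. It follows that $E=0$ and that $e^{-ik}$ belongs to this finite set. This cannot hold on an interval of momenta.

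So (B) holds. By Theorem \ref{th:crit}, the proof of Theorem \ref{th:main} is complete.

\subsection{Consequences and examples}\label{appl}

The first consequence is a qualitative form of the string hypothesis. The second makes rigorous, for these chains, the usual argument that higher charges force elastic scattering \cite{ZZ}.

\begin{prop}
Let $\Rc$ be nondegenerate.

{\rm(i)} For each $N$ there are finitely many functions $\gamma(u)$, rational in $w$, such that outside finitely many momenta every bound state of degree $N$ has transfer eigenvalue $\gamma(u-\theta)$ with $\theta$ real.

{\rm(ii)} The scattering operator $S=(\Omega^+)^*\Omega^-:\cS_N^-\to\cS_N^+$ is unitary. It preserves the number of clusters and the unordered collection of their energies and velocities.
\end{prop}

\begin{proof}
Cut each band at the finitely many zeros of $E$, and define $\theta(k)$ by $d\theta=dk/E$. Then \eqref{transport} becomes $(\partial_u+\partial_\theta)\Lambda=0$, which gives (i).

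The operator $S$ is unitary by Theorem \ref{th:main}. It intertwines the total charges, so it preserves the function $\prod_r\gamma_r(u-\theta_r)$. For almost all momenta, the $\theta_r$ are pairwise incongruent modulo the countable group generated by the zeros and poles of the functions $\gamma$. These functions are nonconstant. So almost everywhere, on $\cS_N^-$ and on $\cS_N^+$, the product determines its factors up to order and constants. The logarithmic derivative of a factor determines the energy $q_1$ and the velocity $-2q_2/q_1$ of the cluster.
\end{proof}

It remains to give examples of nondegenerate solutions.

\emph{Isotropic chains.} Let $V$ be a finite-dimensional irreducible module with highest weight $\lambda$ over a simple Lie algebra, and let $e$ be its highest vector. Give the weight $\mu$ a degree proportional to $(\lambda,\lambda-\mu)$, which is positive for $\mu\ne\lambda$. The standard invariant rational solutions have the expansion
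\[
R(u)=1+\frac{\hbar}{u}\bigl(C-(\lambda,\lambda)\bigr)+O(u^{-2}),
\]
where $C$ is the split Casimir operator and $\hbar\ne0$. On the weight $\mu$ we get $\lambda_a(u)=1-\hbar(\lambda,\lambda-\mu)/u+O(u^{-2})$. This gives (N1). It also gives (N2), since the coefficients of $1/u$ add up and cannot cancel.

The solutions of \cite{KRS,OW} with multiplicity-free $V\ot V$ are unitary, because the eigenvalues of $\Rc$ are products of factors $(b+iu)/(b-iu)$ with real $b$. So Theorem \ref{th:main} applies to the Takhtajan--Babujian chains of every spin \cite{TB} and to the $\mathfrak{sl}_n$ chains in symmetric and exterior powers. It also applies to the orthogonal and symplectic chains in the vector representation, and to the $E_6$ and $E_7$ chains in the minuscule representations.

\emph{Noncompact and supersymmetric chains.} For the $\mathfrak{sl}_2$ chain of spin $-1/2$, and for the $\mathfrak{psu}(2,2|4)$ chain of the one-loop dilatation operator \cite{BS},
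\[
\Rc(u)=\sum_{j\ge0}\ \prod_{l=1}^j\frac{l+iu}{l-iu}\ \mathsf P_j .
\]
Here the $\mathsf P_j$ are the orthogonal projections onto the components of $V\ot V$, and the graded flip acts on the $j$-th component by $(-1)^j$. The operator $\Rc$ is even, so \eqref{YB} holds without signs. The vacuum $e$ is the scalar field $Z$, and the degree is twice the classical dimension minus twice the $R$-charge carried by $Z$. We have
\[
\langle y,A(u)y\rangle=\|y\|^2-\frac iu\sum_jj(j+1)\,\|\mathsf P_j(e\ot y)\|^2+O(u^{-2}).
\]
For $0\neq y\in V_n$ with $n\geq 1$ the sum is positive, because $e\ot y$ is not symmetric. So $\Rc$ is nondegenerate, as in the previous example.

\emph{Anisotropic chains.} For the standard trigonometric $R$-matrices of quantum affine algebras, $A(u)$ tends on the weight $\mu$ to $q^{\pm(\lambda,\lambda-\mu)}$ as $w\to0,\infty$. The ratio of the two limits of a product of translates is then a nonzero power of $q$. So (N1) and (N2) hold if $q$ is not a root of unity, and Theorem \ref{th:main} applies whenever $\Rc$ is unitary. This includes the Hermitian XXZ chains of arbitrary spin \cite{KR} in the critical regime $q=e^{i\eta}$ with $\eta\notin\pi\mathbb Q$.

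\end{document}
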